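\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{defn*}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title{Finite von Neumann Algebras as Calkin Algebras}
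\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B03, 46B28, 46H25, 46L10, 47L10.}

\begin{abstract}
Every finite von Neumann algebra with separable predual, for instance the hyperfinite II$_1$ factor, is shown to be isomorphic to the Calkin algebra $\mathcal{L}(X)/\mathcal{K}(X)$ of a separable Banach space $X$. The same holds for every unital $C^*$-algebra whose unit ball is separable and complete in some unitarily invariant norm. A II$_1$ factor cannot act boundedly on a space of which it is the Calkin algebra. Accordingly, $X$ is obtained as the kernel of a map between two modules that respects the action only up to compact errors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Calkin algebra $\Cal(X)$ of a Banach space $X$ is the quotient of the algebra $\mathcal{L}(X)$ of bounded operators by the ideal $\mathcal{K}(X)$ of compact ones. For $X=\ell_2$ it is the simple $C^*$-algebra studied by Calkin in \cite{Ca}. The realization problem asks which unital Banach algebras are isomorphic to $\Cal(X)$ for some $X$. Not all of them are: Horv\'ath and Kania found obstructions for separable $X$ (\cite{HK}), and Acuaviva and Acuaviva for arbitrary $X$ (\cite{AA}). This paper solves the problem affirmatively for a class of $C^*$-algebras that contains all II$_1$ factors with separable predual.

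Positive results descend from the spaces with few operators of Gowers and Maurey (\cite{GM1}, \cite{GM2}) and from the space of Argyros and Haydon (\cite{AH}), whose Calkin algebra is the scalar field. Later realizations include the convolution algebra $\ell_1(\N_0)$ (Tarbard, \cite{Ta}), the algebras $C(K)$ with $K$ countable (Motakis, Puglisi, and Zisimopoulou, \cite{MPZ}), the finite dimensional semisimple algebras (Kania and Laustsen, \cite{KL}), and the unitization of $\mathcal{K}(c_0)$ (Motakis and Puglisi, \cite{MP}).

The starting point here is the theorem of Motakis (\cite{Mo}) that every separable commutative unital $C^*$-algebra is a Calkin algebra. That paper singles out two directions in which new methods were needed: non-separable algebras (\cite[Problem 2]{Mo}) and genuinely non-commutative ones (\cite[Problem 4]{Mo}, due to Phillips). In the first direction, Liu and Shen (\cite{LS}) have realized bounded inverse limits of sequences of finite dimensional algebras, among them $\ell_\infty$ and $\prod_nM_n$. Their method rests on a separating family of finite dimensional representations. A II$_1$ factor presents both difficulties at once, since it is non-separable and simple. The only smallness it has is that of its unit ball in the $2$-norm of the trace, and this turns out to be enough.

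\begin{defn*}
A norm $\nu$ on a unital $C^*$-algebra $B$ is called {\em invariant} if $\nu(1)=1$ and $\nu(axb)\leq\|a\|\nu(x)\|b\|$ for all $a,x,b\in B$. A Banach algebra $\A$ is called {\em invariantly Polish} if it is a unital subalgebra of a unital $C^*$-algebra $B$ with an invariant norm $\nu$ such that $(B,\nu)$ is separable and $\{a\in\A:\|a\|\leq1\}$ is $\nu$-complete.
\end{defn*}

\begin{thmA}\label{main}
Let $\A$ be invariantly Polish and let $\e>0$. There are a separable Banach space $\X$ and an algebra isomorphism $\Psi$ of $\A$ onto $\Cal(\X)$ such that
\[(1+\e)^{-1}\|a\|\leq\|\Psi(a)\|\leq(1+\e)\|a\|\qquad(a\in\A).\]
\end{thmA}

\begin{corA}\label{examples}
Each of the following is isomorphic to the Calkin algebra of a separable Banach space.
\begin{enumerate}[leftmargin=22pt,label=(\alph*)]
\item Every finite von Neumann algebra with separable predual. This includes the hyperfinite II$_1$ factor and the von Neumann algebra of every countable group.
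\item Every tracially complete $C^*$-algebra, in the sense of \cite{CC}, that is separable in its uniform $2$-norm.
\item Every finite or countable $\ell_\infty$-product of separable unital $C^*$-algebras.
\item The algebra $C(\beta Y)$, for every second countable locally compact Hausdorff space $Y$.
\end{enumerate}
\end{corA}

The emphasis is on the non-separable algebras in this list. With a single factor, item (c) also covers the four algebras in Phillips' question and the algebras of \cite{Mo}. Two features of \cite{Mo} are not retained: $\Psi$ is only almost isometric, and $\X$ is not claimed to be an $\mathcal{L}_\infty$-space.

Item (a) transfers the continuous dimension of Murray and von Neumann to the isomorphic theory of Banach spaces.

\begin{corA}\label{dimension}
There is a separable Banach space $\X$ with the following property. To each complemented subspace $W$ of a finite power of $\X$ one can assign a number $d(W)\in[0,\infty)$ so that $d(\X)=1$, $d(W\oplus W')=d(W)+d(W')$, every value is attained, and $d(W)=d(W')$ if and only if $W$ and $W'$ have isomorphic closed subspaces of finite codimension.
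\end{corA}

In \cite{Mo} a dense subalgebra acts on the space, and in \cite{LS} the whole algebra does. The latter is impossible for a II$_1$ factor (Proposition \ref{obstruction}). Here $\A$ acts on a larger space $\Y$, and $\X$ is a subspace that each $a\in\A$ preserves only up to a compact error. This subspace is cut out by an almost equivariant map that detects non-compactness in the infinite dimensional coordinates of $\Y$. This is the main new device.

Several other ingredients are borrowed. The norm of $\Y$ uses the coding of Maurey and Rosenthal (\cite{MR}) in the manner of \cite{GM1}. It also uses a constraint on weights of the kind found in \cite{OS}, \cite{AM}, and \cite{Mo}, and a James-type sum as in \cite{Li}. Its closest relative is the norm of the reflexive scalar-plus-compact space of Wang and Zhu (\cite{WZ}), which is likewise an $\ell_2$-sum of recursively defined seminorms. Proposition \ref{rigidity} below is a counterpart for modules of \cite[Theorem 1.3]{WZ}, proved by a different estimate that uses exponents increasing to $2$. The plan of first approximating an operator on individual vectors and then comparing the coefficients on test vectors comes from \cite{AH} and, for modules, from \cite{LS}.

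Section \ref{heuristic} explains the idea and constructs the almost equivariant map. It contains all the $C^*$-algebra theory needed for Theorem \ref{main}. The spaces are defined in Section \ref{space} and the embedding $\Psi$ in Section \ref{embedding}. Section \ref{consequences} derives Theorem \ref{main} from two statements about operators, which are proved in Sections \ref{blocks} and \ref{operators}. The corollaries are proved in Section \ref{further}, and Section \ref{problems} lists some questions.

Scalars are complex. A {\em module} over a unital Banach algebra is a Banach space with a unital left action satisfying $\|ax\|\leq\|a\|\|x\|$. A seminorm that satisfies the same inequality is a {\em module seminorm}. An operator is {\em approximable} if it is a norm limit of finite rank operators. Intervals are intervals of $\N=\{1,2,\ldots\}$, and $j<S<S'$ means $j<\min S$ and $\max S<\min S'$.

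From now on $\A$, $B$, and $\nu$ are as in the definition above, and $0<\e\leq1/10$. Note that $\nu\leq\|\cdot\|$. The completion of $(B,\nu)$ is a separable $B$-module, denoted by $B_\nu$.

\section{Heuristics and an almost equivariant map}\label{heuristic}

\subsection{Why the action cannot be exact}
The following observation is not used later, but it dictates the form of the construction.

\begin{prop}\label{obstruction}
If $\Cal(X)$ is isomorphic to a II$_1$ factor $M$, then there is no bounded unital homomorphism from $M$ to $\mathcal{L}(X)$.
\end{prop}

\begin{proof}
The factor $M$ contains the hyperfinite one, and hence a sequence $(u_n)$ of anticommuting self-adjoint unitaries. These satisfy $\|\sum\alpha_nu_n\|\leq2\|\alpha\|_2$. Suppose that $M$ acts boundedly on $X$, and take $x\in X$ and $f\in X^*$ with $f(x)=1$. The maps $\alpha\mapsto\sum\alpha_nu_nx$ from $\ell_2$ to $X$ and $y\mapsto(f(u_ny))_n$ from $X$ to $\ell_2$ are bounded. Their composition on $\ell_2$ has ones on the diagonal, so it is not compact. Consequently the identity of $\ell_2$ factors through $X$, and $X$ has a complemented copy of $\ell_2$. Then $\Cal(X)$ has a left invertible element that is not invertible, whereas $M$ has none.
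\end{proof}

The orbits of a module thus produce unwanted operators, and they have to be broken up. Let $\Y$ be a module with a Schauder decomposition into submodules $E_t$, and consider a linear condition of the form
\[\sum_tJ_tx(t)=\sum_t\Omega_tx(t).\]
The maps $J_t$ will be module maps. The maps $\Omega_t$ will be small, and will commute with the action up to approximable operators. The solutions then form a subspace $\X$ that is invariant up to compact errors. The $\Omega_t$ will be chosen so that, if $x(t)$ runs through a bounded set that is not relatively compact, the right-hand side can be balanced only by using later and later coordinates on the left. In $\X$, therefore, every failure of compactness is visible arbitrarily far along the decomposition. There a coding argument can be applied.

\subsection{The map $\Theta$}
The maps $\Omega_t$ are assembled from a single map $\Theta$. For a II$_1$ factor one cannot work on a Hilbert space, where an operator that commutes with the factor modulo the compacts is a compact perturbation of one that commutes exactly (Popa, \cite{Po}). Hiatt, Peterson, and Popa (\cite{HPP}) showed that such rigidity can fail when compactness is measured in weaker norms. In the same spirit, $\Theta$ goes from a strong norm to a weak one.

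A vector $\zeta$ in a $B$-module is called {\em smooth} if $\|b\zeta\|\leq C_\zeta\nu(b)$ for some constant $C_\zeta$ and all $b\in B$. In that case $x\zeta$ is defined by continuity for all $x\in B_\nu$.

\begin{prop}\label{theta}
There are separable $B$-modules $E$ and $Q$, closed submodules $Q_1\subset Q_2\subset\cdots$ of $Q$, and a bounded operator $\Theta:E\to Q$ with the following properties.
\begin{enumerate}[leftmargin=22pt,label=(\alph*)]
\item\label{th-a} $B\subset E\subset B_\nu$ as modules, $B$ is dense in $E$, $\nu\leq\|\cdot\|_E$, and $\|1\|_E\leq2$. For an absolute constant $C$ and all $b\in B$, $\|b\|_E\leq C\nu(b)^{1/4}\|b\|^{3/4}$.
\item\label{th-b} Let $(f_k)$ be a bounded sequence in the dual of a finite power of $E$ that is not norm null. There are $c>0$ and an infinite set $I\subset\N$ such that $\max_\pm\|\sum_{k\in G}\pm f_k\|\geq c|G|^{1/2}$ for all finite $G\subset I$.
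\item\label{th-c} The smooth vectors in $\bigcup_kQ_k$ are dense in $Q$.
\item\label{th-d} For every $a\in B$ the operator $a\Theta-\Theta a$ is approximable.
\item\label{th-e} A bounded set $G\subset E$ with $\lim_k\sup_{x\in G}\dist(\Theta x,Q_k)=0$ is relatively compact.
\end{enumerate}
\end{prop}

Three standard facts will be used.
\begin{enumerate}[leftmargin=30pt,label=(F\arabic*)]
\item\label{F1} The dual of a $C^*$-algebra has cotype $2$ (\cite{TJ}).
\item\label{F2} For $\varphi\in B^*$ there are a positive $\psi\in B^*$ and a partial isometry $v\in B^{**}$ with $\varphi=\psi(v\,\cdot)$ and $\psi=\varphi(v^*\cdot)$ (polar decomposition, \cite[Section III.4]{Tak}).
\item\label{F3} Given finitely many operators and vectors on a Hilbert space, there is a finite rank contraction that commutes with the operators and fixes the vectors up to any prescribed error in norm (quasicentral approximate units, \cite{Ar}).
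\end{enumerate}

\begin{proof}[Proof of Proposition \ref{theta}]
{\bf Step 1:} The module $E$.

For $m\geq0$ and $x\in B_\nu$ put
\[K_m(x)=\inf\big\{8^m\nu(x-b)+2^{-m}\|b\|:b\in B\big\}.\]
This is a module norm equivalent to $\nu$, and $K_0=\nu$. Let $E$ consist of those $x$ for which $\|x\|_E=(\sum_mK_m(x)^2)^{1/2}$ is finite. It is the real interpolation space $(B_\nu,B)_{3/4,2}$ (see \cite{BL}), and it is isometric to the diagonal of the separable module $Q'=(\bigoplus_m(B_\nu,K_m))_{\ell_2}$. The inequalities in \ref{th-a} follow from $K_m(b)\leq\min\{8^m\nu(b),2^{-m}\|b\|\}$.

Let $B_m$ be $B$ with the equivalent norm $\max\{8^m\nu(b),2^{-m}\|b\|\}$. Since $K_i(b)\leq2^{-|i-m|}\|b\|_{B_m}$, summation defines a bounded operator
\begin{equation}\label{sum}
\Big(\bigoplus_{m\geq0}B_m\Big)_{\ell_2}\longrightarrow E.
\end{equation}
It is onto. Indeed, given $x\in E$, choose $x_m\in B$ with $8^m\nu(x-x_m)+2^{-m}\|x_m\|\leq2K_m(x)$. Then $x=x_0+\sum_{m\geq1}(x_m-x_{m-1})$ and $\|x_m-x_{m-1}\|_{B_m}\leq2K_m(x)+16K_{m-1}(x)$. In particular $B$ is dense in $E$.

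By \eqref{sum}, the dual of a finite power of $E$ embeds isomorphically into an $\ell_2$-sum of spaces isomorphic to $B^*$. If some coordinate of $(f_k)$ is not norm null, then \ref{th-b} follows from \ref{F1}. Otherwise a subsequence of $(f_k)$ is a small perturbation of a disjointly supported sequence bounded away from zero, and \ref{th-b} again follows.

{\bf Step 2:} Factorization through Hilbert spaces.

Let $\Sigma$ be the weak$^*$ compact set of positive $\psi\in B^*$ with $|\psi(b)|\leq\nu(b)$ for all $b$. Make $B^*$ a module by $(b\psi)(y)=\psi(yb)$, and define
\[\iota:B\to\ell_\infty(\Sigma,B^*),\qquad\iota b=(b\psi)_{\psi\in\Sigma}.\]
Clearly $\|\iota b\|\leq\nu(b)$. For the converse, take $\varphi\in B^*$ dominated by $\nu$ with $\varphi(b)=\nu(b)$, and let $\psi$ and $v$ be as in \ref{F2}. Both $v$ and $v^*$ are weak$^*$ limits of contractions in $B$. Hence $\psi\in\Sigma$ and $\nu(b)=\psi(vb)\leq\|b\psi\|$. So $\iota$ extends to an isometric module map on $B_\nu$.

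For $\psi\in\Sigma$ let $(H_\psi,\pi_\psi,\xi_\psi)$ be the GNS representation and put $\|b\|_\psi=\psi(b^*b)^{1/2}$. Invariance of $\nu$ and the Cauchy-Schwarz inequality give, for $\|a\|\leq1$,
\begin{equation}\label{CS}
\|b\|_\psi\leq(\nu(b)\|b\|)^{1/2}\quad\text{and}\quad\|ab\psi\|\leq\nu(a)^{1/2}\|b\|_\psi.
\end{equation}
If $x=\sum_mb_m$ as in \eqref{sum} and $\|a\|\leq 1$, the first inequality yields
\[\|ab_m\|_\psi\leq\min\{2^{-m},2^m\nu(a)^{1/2}\}\|b_m\|_{B_m}.\]
Thus $\hat x=\sum_m\pi_\psi(b_m)\xi_\psi$ converges. It depends only on $x$, because $\xi_\psi$ is cyclic and $\langle\pi_\psi(y)\hat x,\xi_\psi\rangle=\psi(yx)$ for $y\in B$, where $\psi$ has been extended to $B_\nu$. So $x\mapsto\hat x$ is a module map from $E$ to $H_\psi$. Summing over $m$ gives a constant $C_1$, independent of $\psi$, with
\begin{equation}\label{hat}
\|\pi_\psi(a)\hat x\|\leq C_1\nu(a)^{1/4}\|x\|_E\qquad(\|a\|\leq1).
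\end{equation}

{\bf Step 3:} Finite rank approximation of $\iota$.

Fix a $\nu$-dense sequence $(a_i)$ in the unit ball of $B$. By \ref{th-a}, its span is dense in $E$. Let $k\in\N$ and $\psi\in\Sigma$. Apply \ref{F3} to the operators $\pi_\psi(a_i)$ and the vectors $\hat a_i$, $i\leq k$. After a small perturbation this gives a finite rank operator $h$ with $\|h\|\leq2$ and range in $\pi_\psi(B)\xi_\psi$. Write $h\hat x=\pi_\psi(Lx)\xi_\psi$, where $L:E\to B$ is bounded and of finite rank. If the errors were small enough then, for $\|x\|_E\leq1$, $\|a\|\leq1$, and $i\leq k$,
\begin{equation}\label{L}
\begin{gathered}
\|L(ax)\|_\psi\leq2C_1\nu(a)^{1/4},\\
\|a_iLx-L(a_ix)\|_\psi\leq1/k,\qquad\|La_i-a_i\|_\psi\leq1/k.
\end{gathered}
\end{equation}
The elements of $B$ that appear here form a bounded subset of a finite dimensional space. Hence the same $L$ satisfies \eqref{L}, with $1/k$ added to each right-hand side, for all functionals in a weak$^*$ neighbourhood of $\psi$ in $\Sigma$. By compactness there is an assignment $\psi\mapsto L_\psi$, taking finitely many values, for which these weakened inequalities hold on all of $\Sigma$.

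Define the finite rank operator $F_k:E\to\ell_\infty(\Sigma,B^*)$ by $F_kx=((L_\psi x)\psi)_{\psi\in\Sigma}$. By \eqref{CS}, for $\|a\|\leq1$ and $i\leq k$,
\begin{gather*}
\|F_ka\|\leq2C_1\nu(a)^{1/4}+1/k,\qquad\|aF_k\|\leq(2C_1+1)\nu(a)^{1/2},\\
\|a_iF_k-F_ka_i\|\leq2/k,\qquad\|F_k(a_i)-\iota(a_i)\|\leq2/k.
\end{gather*}
In the first three inequalities, elements of $B$ stand for multiplication operators. The sequence $(F_k)$ is bounded, and so it converges to $\iota$ pointwise on $E$. Any contraction $a\in B$ can be written as $a_i+2a'$ with $\|a'\|\leq1$ and $\nu(a')$ as small as desired. Therefore
\begin{equation}\label{central}
\lim_k\|aF_k-F_ka\|=0\qquad\text{for every }a\in B.
\end{equation}

{\bf Step 4:} The map $\Theta$.

The families $(b_\psi\psi)_\psi$ with $\sup_\psi\|b_\psi\|<\infty$ are smooth and form a $B$-invariant linear space. Hence the closed submodule $N$ generated by $\iota(1)$ and the ranges of the $F_k$ is separable and has a dense set of smooth vectors. It contains $\iota(B_\nu)$. Put $Q=Q'\oplus_\infty c_0(N)$, and let $Q_k$ consist of the vectors whose coordinates of index at least $k$ vanish in both summands. Then \ref{th-c} holds. Define
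\[\Theta x=\big((x)_{m\geq0},\,(\iota x-F_kx)_{k\geq1}\big).\]
The operator $a\Theta-\Theta a$ has first component zero and second component $(F_ka-aF_k)_k$. So \ref{th-d} follows from \eqref{central}.

Finally, $\dist(\Theta x,Q_k)$ dominates both $\|\iota x-F_kx\|$ and $(\sum_{m\geq k}K_m(x)^2)^{1/2}$. If $G$ is as in \ref{th-e}, the first bound shows that $G$ is totally bounded for $\nu$, and hence for each $K_m$. The second then shows that it is totally bounded in $E$.
\end{proof}

\section{The module $\Y$ and its subspace $\X$}\label{space}

\subsection{The coordinates}
For $m\in\N$ and $x\in B_\nu$ put
\[\nu_m(x)=\inf\{\|a\|+m\nu(x-a):a\in\A\}.\]
This is an $\A$-module norm with $\nu\leq\nu_m\leq m\nu$ and $\nu_m(1)=1$. The unit ball of $\A$ is $\nu$-closed, so
\begin{equation}\label{norming}
\sup_m\nu_m(a)=\|a\|\qquad(a\in\A).
\end{equation}
Fix a sequence $(m(t))_{t\in\N}$ in which every natural number occurs infinitely often.

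Let $Z$ be the $c_0$-sum of copies of $Q$ indexed by the pairs $(t,i)$ with $t\in\N$ and $0\leq i\leq t$. Let $Z_k$ be the submodule of vectors all of whose entries lie in $Q_k$. By Proposition \ref{theta} \ref{th-c}, there is a sequence $(\zeta_i)_{i\geq1}$ of smooth vectors in $\bigcup_kZ_k$ that is dense in $Z$.

For $t\in\N$ let $E_t=E^{t+1}$. For $e=(e_0,\ldots,e_t)\in E_t$ define
\[J_te=\sum_{i=1}^te_i\zeta_i,\qquad\|e\|=\max\Big\{\nu_{m(t)}(e_0),\;\|J_te\|,\;\frac1t\max_{0\leq i\leq t}\|e_i\|_E\Big\}.\]
This norm is equivalent to the product norm, and it makes $E_t$ an $\A$-module. For fixed $e_1,\ldots,e_n\in E$,
\begin{equation}\label{late}
\lim_{t\to\infty}\big\|(0,e_1,\ldots,e_n,0,\ldots,0)\big\|_{E_t}=\Big\|\sum_{i=1}^ne_i\zeta_i\Big\|.
\end{equation}
Let $\Omega_t:E_t\to Z$ send $e$ to the vector with entry $\e_t\Theta e_i$ in position $(t,i)$, $0\leq i\leq t$, and zeros elsewhere. Here $\e_t>0$ is so small that $\|\Omega_t\|\leq\e2^{-t}$.

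Denote by $\Y_{00}$ the space of finitely supported sequences $x=(x(t))_t$ with $x(t)\in E_t$, and by $P_S$ the restriction to an interval $S$. For $x\in\Y_{00}$ put
\[Jx=\sum_tJ_tx(t),\qquad\Omega x=\sum_t\Omega_tx(t),\qquad\gamma(x)=\max\big\{\|Jx\|,\max_t\|x(t)\|\big\},\]
and define the James-type norm
\[V(x)=\sup\Big\{\Big(\sum_i\gamma(P_{S_i}x)^2\Big)^{1/2}:S_1<S_2<\cdots<S_n\text{ intervals}\Big\}.\]

\subsection{The norm}
Put $n_0=r_0=1$. For $j\geq1$ choose $\theta_j$, $r_j$, and $n_j$, in this order, as follows.
\begin{enumerate}[leftmargin=30pt,label=(P\arabic*)]
\item\label{P1} $\theta_j=\e4^{-j}n_{j-1}^{-2}$.
\item\label{P2} $r_{j-1}<r_j<2$ and $n_{j-1}^{1/r_j-1/2}\leq2$.
\item\label{P3} The integer $n_j>n_{j-1}$ is so large that $\Lambda_j=\theta_jn_j^{1/r_j-1/2}$ satisfies $\Lambda_j\geq D_j/\theta_j$, where $D_j=1+\sum_{i<j}\Lambda_i$.
\end{enumerate}
Then $\Lambda_j\to\infty$, and $\sum_{j>l}\theta_j\leq\e/(3n_l^2)$ for all $l\geq0$.

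Fix a countable set $\mathcal{D}$ of pairs $(S,y)$, where $S$ is a non-empty finite interval and $y\in P_S\Y_{00}$. Choose it so that, for each $S$, the corresponding vectors $y$ are dense in $\bigoplus_{t\in S}E_t$. Let $\sigma$ be an injection that assigns to each tuple $(j;(S_1,y_1),\ldots,(S_i,y_i))$, with $j\in\N$, $i\geq0$, and pairs from $\mathcal{D}$, an even number greater than $j$ and than all elements of $S_1,\ldots,S_i$.

\begin{dfn}
Let $j$ be odd. A sequence $(S_i,y_i)_{i=1}^{n_j}$ in $\mathcal{D}$ is {\em $j$-special} if
\[\min S_i=\sigma\big(j;(S_1,y_1),\ldots,(S_{i-1},y_{i-1})\big)\qquad(1\leq i\leq n_j).\]
In particular, $j<S_1<\cdots<S_{n_j}$.
\end{dfn}

Let $\mathcal{P}$ be the set of all sequences $p=(p_j)_{j\geq1}$ of $\A$-module seminorms on $\Y_{00}$ such that, for all $x$ and all intervals $S$,
\[p_j(P_Sx)\leq p_j(x)\leq2\theta_j\sum_t\|x(t)\|\qquad\text{and}\qquad p_j(P_{[1,j]}x)=0.\]
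Given $p\in\mathcal{P}$, define the module seminorms
\begin{align*}
|x|_S&=\Big(V(P_Sx)^2+\sum_{j\in S}p_j(P_Sx)^2\Big)^{1/2},\\
q_{S,y}(x)&=\inf\big\{p_{\min S}(P_Sx-ay)+\|a\|:a\in\A\big\},\\
\hat p_j(x)&=\theta_j\sup\Big\{\Big(\sum_{i=1}^{n_j}|x|_{S_i}^{r_j}\Big)^{1/r_j}:j<S_1<\cdots<S_{n_j}\text{ finite intervals}\Big\}.
\end{align*}
Here $S$ is an interval, possibly infinite, and $y\in\Y_{00}$. For even $j$ put $p'_j=\hat p_j$. For odd $j$ put
\[p_j'(x)=\theta_j\sup\Big\{\Big(\sum_{i=1}^{n_j}q_{S_i,y_i}(P_Ix)^{r_j}\Big)^{1/r_j}:(S_i,y_i)_i\text{ is $j$-special, $I$ an interval}\Big\}.\]
Taking $a=0$ shows that $q_{S,y}(P_Ix)\leq|x|_S$. Hence $p_j'\leq\hat p_j$ for all $j$.

\begin{lem}
There is $p\in\mathcal{P}$ with $p'=p$.
\end{lem}

\begin{proof}
For $p\in\mathcal{P}$ one has $|x|_S\leq2\sum_{t\in S}\|x(t)\|$, which gives the required upper bound for $p_j'$. The other conditions for $p'\in\mathcal{P}$ are immediate. The set $\mathcal{P}$ contains zero and is closed under pointwise suprema, so it is a complete lattice. The map $p\mapsto p'$ preserves order, and the Knaster-Tarski theorem provides a fixed point.
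\end{proof}

Fix such a $p$. Let $\Y$ be the completion of $\Y_{00}$ under
\[\|x\|=|x|_\N=\Big(V(x)^2+\sum_jp_j(x)^2\Big)^{1/2}.\]
All of the above seminorms and operators extend to $\Y$ by continuity, with $\|J\|\leq1$ and $\|\Omega\|\leq\e$. Write $|x|_{>L}$ for $|x|_{(L,\infty)}$. This seminorm discards the first $L$ coordinates and also the first $L$ seminorms $p_j$.

\begin{rem}\label{basic}
The following properties will be used repeatedly.
\begin{enumerate}[leftmargin=24pt,label=(\roman*)]
\item\label{N1} $\Y$ is a separable $\A$-module, the $P_S$ are contractive module maps, and $P_{[1,n]}x\to x$. If $t\in S$, then $\|x(t)\|\leq|x|_S\leq\|x\|$. If $\supp x=\{t\}$, then $\|x\|\leq(1+\e)\|x(t)\|$.
\item\label{N2} If $S_1,S_2,\ldots$ are disjoint subintervals of $S$, then $\sum_i|x|_{S_i}^2\leq|x|_S^2$. Moreover, $|P_Ix|_S\leq|x|_S$ and $|x|_{(L,n]}=|P_{[1,n]}x|_{>L}$.
\item\label{N3} If $l$ is even and $l<S_1<\cdots<S_{n_l}$ are finite intervals, then
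\[\sum_{i=1}^{n_l}|x|_{S_i}\leq\frac{\sqrt{n_l}}{\Lambda_l}\,p_l(x).\]
\item\label{N4} If $(b_n)$ is bounded in $\A$ and $\nu(b_n)\to0$, then $b_nx\to0$ for all $x\in\Y$.
\end{enumerate}
The first two follow from the definitions, and the third from H\"older's inequality. For the fourth it suffices to consider $x\in\Y_{00}$ with all entries in $B$, and there Proposition \ref{theta} \ref{th-a} applies.
\end{rem}

\subsection{Definition of $\X$}
\begin{dfn}
Put $\Phi=J-\Omega:\Y\to Z$ and $\X=\ker\Phi$. For $L\in\N$ let $\X_L=\{x\in\X:P_{[1,L]}x=0\}$.
\end{dfn}

\section{Multiplication operators and their classes in $\Cal(\X)$}\label{embedding}

\subsection{Correcting errors}
An error in the equation $\Phi x=0$ can be absorbed by late coordinates at a bounded cost.

\begin{lem}\label{lifting}
Let $W$ be a Banach space, $R:W\to Z$ an approximable operator, and $L\in\N$. There is an approximable operator $\tilde R:W\to\Y$ with $\Phi\tilde R=R$, $P_{[1,L]}\tilde R=0$, and $\|\tilde R\|\leq2\|R\|$.
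\end{lem}

\begin{proof}
Assume $R\neq0$. Choose $f_1,\ldots,f_n\in W^*$ such that $R_0=\sum_{i\leq n}f_i(\cdot)\zeta_i$ satisfies $\|R-R_0\|\leq\|R\|/10$. For $t>\max\{n,L\}$ let $U_tw\in\Y$ be supported at $t$, with value $(0,f_1(w)1,\ldots,f_n(w)1,0,\ldots,0)$ there. Then $JU_t=R_0$, $\limsup_t\|U_t\|\leq(1+\e)\|R_0\|$, and $\|\Omega U_t\|\to0$. So, for large $t$,
\[\|U_t\|\leq\tfrac32\|R\|\qquad\text{and}\qquad\|R-\Phi U_t\|\leq\tfrac14\|R\|.\]
Repeat the argument with $R-\Phi U_t$ in place of $R$, continue in this way, and sum the resulting series of finite rank operators.
\end{proof}

\begin{cor}\label{vectors}~
\begin{enumerate}[leftmargin=24pt,label=(\roman*)]
\item\label{section} For each finite dimensional subspace $F$ of $P_{[1,L]}\Y$ there is a linear map $U_F:F\to\X$ with $\|U_F\|\leq4$ and $P_{[1,L]}U_Fy=y$ for $y\in F$.
\item\label{test} For $t\geq2$ there is $d_t\in\X_{t-1}$ with $d_t(t)=(1,0,\ldots,0)$ and $\|d_t\|\leq1+\e+2^{-t}$.
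\end{enumerate}
\end{cor}

\begin{proof}
For \ref{section}, apply Lemma \ref{lifting} to $R=\Phi|_F$ and put $U_Fy=y-\tilde Ry$. For \ref{test}, let $y$ be supported at $t$ with value $(1,0,\ldots,0)$. Then $\|y\|\leq1+\e$ and $\|\Phi y\|=\|\Omega y\|\leq\e2^{-t}$. Apply the same construction with $F=\C y$ and $L=t$.
\end{proof}

The $d_t$ will be called {\em test vectors}.

\subsection{The embedding $\Psi:\A\to\Cal(\X)$}
\begin{prop}\label{psi}
For each $a\in\A$ there is $T_a\in\mathcal{L}(\X)$ such that $x\mapsto T_ax-ax$ is a compact operator from $\X$ to $\Y$. The formula $\Psi(a)=T_a+\mathcal{K}(\X)$ defines a unital homomorphism, and
\[(1+\e)^{-1}\|a\|\leq\|\Psi(a)\|\leq(1+4\e)\|a\|.\]
\end{prop}

\begin{proof}
By Proposition \ref{theta} \ref{th-d}, $R_a=a\Omega-\Omega a$ is approximable, and $\|R_a\|\leq2\e\|a\|$. Since $J$ is a module map, $\Phi(ax)=R_ax$ for $x\in\X$. Thus $T_ax=ax-\tilde R_ax$ lies in $\X$, and $\|T_a\|\leq(1+4\e)\|a\|$.

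The compactness condition in the statement determines $T_a$ modulo $\mathcal{K}(\X)$. It is satisfied by $T_a+\la T_b$ for the element $a+\la b$, by $T_aT_b$ for $ab$, and by the identity for $1$. So $\Psi$ is a unital homomorphism.

Let $K\in\mathcal{K}(\X)$. The vectors $(T_a-K)d_t-ad_t$ lie in a compact subset of $\Y$, so their $t$'th coordinates tend to zero. Hence
\[\|(T_a-K)d_t\|\geq\nu_{m(t)}(a)-o(1).\]
Letting $t\to\infty$ with $m(t)=m$ gives $(1+\e)\|T_a-K\|\geq\nu_m(a)$. Now use \eqref{norming}.
\end{proof}

\section{The consequences of the coding for $\Cal(\X)$}\label{consequences}

It remains to see that $\Psi$ is onto. This rests on two statements whose proofs are deferred. Call an operator $R:\X\to\Y$ {\em negligible} if
\[\sup\big\{|Rx|_{>L}:x\in\X_L,\ \|x\|\leq1\big\}\longrightarrow0\qquad\text{as }L\to\infty.\]
The supremum is non-increasing in $L$. The negligible operators form a linear space that contains all compact operators.

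\begin{thm}\label{symbol}
For every $T\in\mathcal{L}(\X)$ there is $c\in\A$ such that $x\mapsto Tx-cx$ is negligible.
\end{thm}

\begin{thm}\label{compact}
Every negligible operator from $\X$ to $\X$ is compact.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Given $T\in\mathcal{L}(\X)$, take $c$ from Theorem \ref{symbol}. By Proposition \ref{psi}, $T-T_c$ is negligible, and by Theorem \ref{compact} it is compact. Thus $\Psi$ is onto. The stated bounds are obtained by running the construction with $\e/4$ in place of $\e$.
\end{proof}

\section{Estimates on block sequences}\label{blocks}

This section takes place entirely in $\Y$. Vectors in $\Y_{00}$ are called {\em successive} if their supports are.

\subsection{Two upper estimates}
The first lemma controls the seminorms of small index, and the second those of large index.

\begin{lem}\label{low}
Let $x\in\Y$ be supported in $(l,\infty)$. Then $p_l(x)\leq\Lambda_l|x|_{>l}$, and
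\begin{align}
p_j(x)&\leq\theta_j\|x\|+\Lambda_j|x|_{>l}\qquad(j\leq l),\label{low1}\\
\|x\|&\leq2p_l(x)+2D_l|x|_{>l}.\label{low2}
\end{align}
\end{lem}

\begin{proof}
Let $j\leq l$ and consider intervals $j<S_1<\cdots<S_{n_j}$ in the definition of $\hat p_j(x)$. Those contained in $[1,l]$ contribute nothing. At most one contains both $l$ and $l+1$, and it contributes at most $\theta_j\|x\|$. If $j=l$, there is no such interval. By H\"older's inequality and Remark \ref{basic} \ref{N2}, the remaining intervals contribute at most $\Lambda_j|x|_{>l}$. This proves the first two assertions.

For \eqref{low2}, insert \eqref{low1} for $j<l$ into $\|x\|\leq|x|_{>l}+\sum_{j\leq l}p_j(x)$, and use $\sum_j\theta_j\leq1/2$.
\end{proof}

\begin{lem}\label{high}
Let $n\leq n_l$, and let $x_1,\ldots,x_n$ be successive vectors with $\|x_k\|\leq1$ and $Jx_k=0$. Then $|\sum_kx_k|_{>l}\leq4\sqrt n$.
\end{lem}

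\begin{proof}
Put $x=\sum_kx_k$ and $\rho=r_{l+1}$. For any interval $S$, at most two of the vectors $JP_Sx_k$ are non-zero. Thus $\gamma(P_Sx)^2\leq2\sum_k\gamma(P_Sx_k)^2$. Since $\rho\leq2$, every interval $I$ satisfies
\begin{equation}\label{ground}
V(P_Ix)\leq\sqrt2\Big(\sum_kV(P_Ix_k)^\rho\Big)^{1/\rho}.
\end{equation}
The claim is that, for all $j>l$ and all intervals $I$,
\begin{equation}\label{claim}
p_j(P_Ix)\leq\sqrt2\Big(\sum_kp_j(P_Ix_k)^\rho\Big)^{1/\rho}+2n^2\theta_j.
\end{equation}
If \eqref{claim} holds for all indices in an interval $S$, then \eqref{ground} and Minkowski's inequality give
\begin{equation}\label{window}
|P_Ix|_S\leq\sqrt2\Big(\sum_k|P_Ix_k|_S^\rho\Big)^{1/\rho}+2n^2\sum_{i\in S}\theta_i.
\end{equation}
For $j\geq\max\supp x$ the left side of \eqref{claim} vanishes, so one may argue by downward induction on $j$.

Let $j$ be even. Apply \eqref{window} to intervals $j<S_1<\cdots<S_{n_j}$ and take the $\ell_{r_j}$-norm. Since $\rho\leq r_j$ and $\sum_i\theta_i\leq1$, Minkowski's inequality yields \eqref{claim}.

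Let $j$ be odd. Fix a $j$-special sequence $(S_i,y_i)_i$ and an interval $I'\subset I$. Fewer than $n$ of the $S_i$ meet the supports of two different $x_k$. For each of these, $q_{S_i,y_i}(P_{I'}x)\leq\|x\|\leq n$. For every other $i$ there is $k$ with $q_{S_i,y_i}(P_{I'}x)=q_{S_i,y_i}(P_{I'}x_k)$. Hence
\[p_j(P_Ix)\leq\Big(\sum_kp_j(P_Ix_k)^{r_j}\Big)^{1/r_j}+n^2\theta_j,\]
which implies \eqref{claim}.

Finally, use \eqref{window} with $S=(l,\infty)$ and $I=\N$. By \ref{P1} and \ref{P2},
\[|x|_{>l}\leq\sqrt2\,n^{1/\rho}+1\leq2\sqrt{2n}+1\leq4\sqrt n.\qedhere\]
\end{proof}

\subsection{Exact vectors and dependent sequences}
In Gowers-Maurey and Argyros-Haydon spaces, exact vectors are built from rapidly increasing sequences. Here every bounded block sequence in $\ker J$ will do.

\begin{lem}\label{exact}
Let $x_1,\ldots,x_{n_l}$ be successive vectors supported in $(l,\infty)$, with $\|x_k\|\leq1$ and $Jx_k=0$. Then $u=(\Lambda_l\sqrt{n_l})^{-1}\sum_kx_k$ satisfies
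\[\|u\|\leq9\qquad\text{and}\qquad p_j(u)\leq13\,\theta_{\min\{j,l\}}\quad\text{for }j\neq l.\]
\end{lem}

\begin{proof}
By Lemma \ref{high} and \ref{P3}, $|u|_{>l}\leq4/\Lambda_l\leq4\theta_l/D_l$. This settles the case $j>l$. Lemma \ref{low} gives $p_l(u)\leq4$, then $\|u\|\leq8+8\theta_l\leq9$, and then $p_j(u)\leq9\theta_j+4\theta_l$ for $j<l$.
\end{proof}

\begin{prop}\label{rigidity}
Let $I_1<I_2<\cdots$ be finite intervals, and let $x_k$ be supported in $I_k$, with $\|x_k\|\leq1$ and $Jx_k=0$. Let $(z_k)$ be a sequence in $\Y$ such that, for all finitely supported scalar sequences $(\alpha_k)$,
\begin{equation}\label{dominate}
\Big\|\sum_k\alpha_kz_k\Big\|\leq\Big\|\sum_k\alpha_kx_k\Big\|+\max_k|\alpha_k|.
\end{equation}
Then, for every $\la>0$,
\[\liminf_k\;\inf_{a\in\A}\big\{|z_k-ax_k|_{I_k}+\la\|a\|\big\}\leq2\la.\]
\end{prop}

\begin{proof}
The formula $\mu_k(z)=\inf_{a\in\A}\{|z-ax_k|_{I_k}+\la\|a\|\}$ defines a seminorm on $\Y$. Suppose that the conclusion fails. After discarding finitely many terms, there is $\delta>2\la$ with $\mu_k(z_k)\geq\delta$ for all $k$. Fix $\la'>\la$ and $\delta'<\delta$ with $\delta'>2\la'$.

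The following consequence of convexity will be used twice. If $\mu$ is a seminorm, then the average of $\mu(\sum_ms_mz_m)$ over all signs $s_m=\pm1$ is at least $\mu(z_k)$ for each $k$ in the sum.

{\bf Step 1:} For each even $l$ there are $(S,y)\in\mathcal{D}$ with $\min S=l$ and vectors
\[u=\frac1{\Lambda_l\sqrt{n_l}}\sum_{k\in G}s_kx_k,\qquad v=\frac1{\Lambda_l\sqrt{n_l}}\sum_{k\in G}s_kz_k,\]
where $|G|=n_l$, $s_k=\pm1$, and $I_k\subset S\setminus\{l\}$ for $k\in G$, such that
\[q_{S,y}(u)\leq\la'\qquad\text{and}\qquad q_{S,y}(v)\geq\delta'.\]

Take any set $G$ of $n_l$ indices $k$ with $l<I_k$, and a finite interval $S$ that starts at $l$ and contains these $I_k$. Choose the signs so that $z=\sum_{k\in G}s_kz_k$ satisfies $\sum_{k\in G}\mu_k(z)\geq n_l\delta$. By Remark \ref{basic} \ref{N3}, for every $a\in\A$,
\[p_l(P_Sv-au)+\la\|a\|\geq\frac1{n_l}\sum_{k\in G}\big(|z-s_kax_k|_{I_k}+\la\|a\|\big)\geq\delta.\]
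This says that $q_{S,u/\la}(v)\geq\delta$. The choice $a=\la1$ shows that $q_{S,u/\la}(u)\leq\la$. If $\|y-y'\|\leq\eta$, then each of $q_{S,y}$ and $q_{S,y'}$ is at most $1+\eta$ times the other. So any $(S,y)\in\mathcal{D}$ with $y$ close enough to $u/\la$ is as required.

{\bf Step 2:} For each odd $j$, $\delta'\leq2\la'+75\theta_j$.

Put $n=n_j$. Use Step 1 repeatedly, each time with the value of $l$ prescribed by $\sigma$. This produces a $j$-special sequence $(S_i,y_i)_{i=1}^n$ with associated vectors $u_i$ and $v_i$. Write $l_i=\min S_i$. Choose signs $s_i'$ such that $w'=\sum_is_i'v_i$ satisfies $\sum_iq_{S_i,y_i}(w')\geq n\delta'$. By H\"older's inequality,
\begin{equation}\label{lower}
\|w'\|\geq p_j(w')\geq\theta_jn^{1/r_j}\delta'=\delta'\Lambda_j\sqrt n.
\end{equation}

Put $w=\sum_is_i'u_i$. To estimate $p_j(w)$, fix an interval $I$ and a $j$-special sequence $(S_i',y_i')_i$. Let $i_0\in\{0,\ldots,n\}$ be the length of its longest common initial segment with $(S_i,y_i)_i$. The terms $q_{S_i',y_i'}(P_Iw)$ are bounded as follows.
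\begin{itemize}[leftmargin=16pt]
\item For $i\leq i_0$ the term equals $q_{S_i,y_i}(P_Iu_i)$. This is at most $\la'$, except for at most two indices at which $I$ cuts the support of $u_i$. For those it is at most $9$.
\item For $i>i_0$ the term is at most $\sum_mp_{l}(u_m)$, where $l=\min S_i'>j$. By Lemma \ref{exact}, the summands with $l_m\neq l$ are at most $13\theta_{j+1}$. Since $\sigma$ is injective, $l_m=l$ occurs only when $m=i=i_0+1$, and that summand is at most $9$.
\end{itemize}
It follows from \ref{P1} that
\[p_j(w)\leq\theta_j\big(\la'n^{1/r_j}+27+13n^2\theta_{j+1}\big)\leq\la'\Lambda_j\sqrt n+1.\]
Lemma \ref{high}, applied to the vectors $s_i'u_i/9$, gives $|w|_{>j}\leq36\sqrt n$. The vectors $w$ and $w'$ are formed from $(x_k)$ and $(z_k)$ with the same coefficients, all of modulus at most one. So, by \eqref{dominate} and \eqref{low2},
\[\|w'\|\leq\|w\|+1\leq2\la'\Lambda_j\sqrt n+3+72D_j\sqrt n.\]
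Compare this with \eqref{lower}, divide by $\Lambda_j\sqrt n$, and use \ref{P3} to complete Step 2.

Letting $j\to\infty$ contradicts $\delta'>2\la'$.
\end{proof}

\section{Operators on $\X$}\label{operators}

\subsection{The coefficient of an operator}
At first the element of $\A$ that approximates an operator is allowed to depend on the vector.

\begin{lem}\label{local}
Let $T\in\mathcal{L}(\X)$ with $\|T\|\leq1$, and let $\eta>0$. There is $L\in\N$ such that for every $x\in\X_L$ there is $a\in\A$ with
\[\|a\|\leq3\qquad\text{and}\qquad|Tx-ax|_{>L}\leq\eta\|x\|.\]
\end{lem}

\begin{proof}
Suppose not. Then for every $L$ there is $x\in\X_L$ with $\|x\|=1/2$ such that $|Tx-ax|_{>L}>\eta/2$ whenever $\|a\|\leq3$. Note that $\|Jx\|=\|\Omega x\|\leq\e2^{-L}$. Truncate $x$ far out, and cancel the image of the truncation under $J$ by one late coordinate, using \eqref{late}. This gives $x'\in\Y_{00}$ supported in $(L,\infty)$, with $Jx'=0$ and $\|x-x'\|\leq2^{-L}$.

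Choose recursively $L_1<L_2<\cdots$, with corresponding vectors $x_k$ and $x_k'$, so that $x_k'$ is supported in $I_k=(L_k,L_{k+1}]$ and $\|P_{(L_{k+1},\infty)}Tx_k\|\leq2^{-k}$. Since $\|x_k-x_k'\|\leq2^{-k}$, the sequences $(x_k')$ and $(Tx_k)$ satisfy the hypotheses of Proposition \ref{rigidity}.

Put $\la=\eta/6$. If $\|a\|>3$, then $\la\|a\|>3\la$. If $\|a\|\leq3$, then
\[|Tx_k-ax_k'|_{I_k}\geq|Tx_k-ax_k|_{>L_k}-4\cdot2^{-k}\geq3\la-4\cdot2^{-k}.\]
This contradicts Proposition \ref{rigidity}.
\end{proof}

The dependence on $x$ is removed by adding a test vector to $x$.

\begin{proof}[Proof of Theorem \ref{symbol}]
Assume $\|T\|\leq1$. Let $c_t\in B_\nu$ be the entry of index zero of $(Td_t)(t)$. Fix $0<\eta<1$, and take $L$ from Lemma \ref{local}.

{\bf Step 1:} If $x\in\X_L$ and $\|x\|\leq2$, then for all sufficiently large $t$ there is $a\in\A$ with
\begin{equation}\label{pair}
\|a\|\leq3,\qquad\nu_{m(t)}(c_t-a)\leq5\eta,\qquad|Tx-ax|_{>L}\leq7\eta.
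\end{equation}

Let $t>L$. The vector $d_t$ has norm at most $2$ and vanishes before $t$. So Lemma \ref{local}, applied to $d_t$, gives $|Td_t|_{(L,t)}\leq2\eta$. Applied to $x+d_t$, it gives $a$ with $\|a\|\leq3$ and
\[|(Tx-ax)+(Td_t-ad_t)|_{>L}\leq4\eta.\]
Restricting to the coordinate $t$ and to the interval $(L,t)$ yields
\[\nu_{m(t)}(c_t-a)\leq4\eta+\|(Tx-ax)(t)\|\qquad\text{and}\qquad|Tx-ax|_{(L,t)}\leq6\eta.\]
For large $t$ one has $\|P_{[t,\infty)}Tx\|+3\|P_{[t,\infty)}x\|\leq\eta$, and \eqref{pair} follows.

{\bf Step 2:} The sequence $(c_t)$ converges in $B_\nu$ to some $c\in\A$ with $\|c\|\leq3$.

Use Step 1 with $x=d_s$, where $s>L$. The last inequality in \eqref{pair} implies $\nu(c_s-a)\leq7\eta$. Hence $\nu(c_s-c_t)\leq12\eta$ for all large $t$. As $\eta$ was arbitrary, $(c_t)$ is Cauchy. By \eqref{pair}, its limit lies in the $\nu$-closure of $\{a\in\A:\|a\|\leq3\}$, and this set is $\nu$-complete.

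{\bf Step 3:} If $x\in\X_L$ and $\|x\|\leq1$, then $|Tx-cx|_{>L}\leq14\eta$.

By Remark \ref{basic} \ref{N4}, there is $m$ such that $\|bx\|\leq\eta$ for all $b\in\A$ with $\|b\|\leq12$ and $\nu(b)\leq6/m$. Choose $t$ with $m(t)=m$, so large that Step 1 applies and $\nu_m(c_t-c)<\eta$. For $a$ as in \eqref{pair}, $\nu_m(a-c)<6\eta$. Thus $a-c=b'+b$ with $b',b\in\A$, $\|b'\|\leq6\eta$, and $\nu(b)\leq6\eta/m$. Since $\|b\|\leq12$,
\[|Tx-cx|_{>L}\leq|Tx-ax|_{>L}+\|b'x\|+\|bx\|\leq14\eta.\]
The element $c$ does not depend on $\eta$, so the theorem follows.
\end{proof}

\subsection{Compactness}
The next statement is the reason for introducing $\Omega$. It says that the seminorms $|\cdot|_{>L}$ detect every failure of compactness in $\X$, even when the coordinates $E_t$ are infinite dimensional.

\begin{prop}\label{criterion}
A bounded set $G\subset\X$ with $\lim_L\sup_{x\in G}|x|_{>L}=0$ is relatively compact.
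\end{prop}

\begin{proof}
Let $L<l$, $x\in G$, and $y=P_{(l,\infty)}x$. By \eqref{low1},
\[\|y\|\leq|y|_{>L}+\sum_{j\leq L}p_j(y)\leq|x|_{>L}+\tfrac12\|y\|+D_{L+1}|x|_{>l}.\]
Letting first $l$ and then $L$ tend to infinity gives
\begin{equation}\label{tails}
\lim_l\sup_{x\in G}\|P_{(l,\infty)}x\|=0.
\end{equation}

For each $l$ there is $k$ with $\zeta_1,\ldots,\zeta_l\in Z_k$, and then $JP_{[1,l]}\Y\subset Z_k$. Since $\Omega x=Jx$ on $\X$, it follows that $\dist(\Omega x,Z_k)\leq\|P_{(l,\infty)}x\|$ for $x\in G$. Therefore $\lim_k\sup_{x\in G}\dist(\Omega x,Z_k)=0$.

The entry of $\Omega x$ in position $(t,i)$ is $\e_t\Theta(x(t)_i)$. By Proposition \ref{theta} \ref{th-e}, the set $\{x(t):x\in G\}$ is relatively compact in $E_t$ for each $t$. Together with \eqref{tails}, this proves the statement.
\end{proof}

A negligible operator is controlled only on vectors with remote support. The initial coordinates are handled by a cotype argument.

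\begin{proof}[Proof of Theorem \ref{compact}]
Suppose that $T\in\mathcal{L}(\X)$ is negligible but not compact. By Proposition \ref{criterion}, there are $\delta>0$, vectors $x_k$ in the unit ball of $\X$, and finite intervals $S_1<S_2<\cdots$ with $|Tx_k|_{S_k}>\delta$. By the Hahn-Banach theorem, choose $g_k\in\Y^*$ with $|g_k(y)|\leq|y|_{S_k}$ for all $y$ and $g_k(Tx_k)>\delta$. Fix $L$ such that
\begin{equation}\label{neg}
|Tx|_{>L}\leq\frac{\delta}{10}\|x\|\qquad(x\in\X_L).
\end{equation}

The space $W=P_{[1,L]}\Y$ is isomorphic to a finite power of $E$. Let $\mathcal{U}$ be an ultrafilter on the set of finite dimensional subspaces of $W$ that contains $\{F:w\in F\}$ for each $w\in W$. With $U_F$ as in Corollary \ref{vectors} \ref{section}, define $f_k\in W^*$ by
\[f_k(w)=\lim_{F\to\mathcal{U}}g_k(TU_Fw).\]
Then $\|f_k\|\leq4\|T\|$. Let $l$ be even, and let $G$ be any set of $n_l$ indices $k$ with $l<S_k$. By Remark \ref{basic} \ref{N3}, for all choices of signs,
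\[\Big\|\sum_{k\in G}\pm f_k\Big\|\leq4\|T\|\Big\|\sum_{k\in G}\pm g_k\Big\|\leq\frac{4\|T\|}{\Lambda_l}|G|^{1/2}.\]
Since $\Lambda_l\to\infty$, Proposition \ref{theta} \ref{th-b} shows that $\|f_k\|\to0$.

Pick $k$ with $L<S_k$ and $\|f_k\|<\delta/2$, and put $w=P_{[1,L]}x_k$. There is $F$ containing $w$ with $|g_k(TU_Fw)|<\delta/2$. The vector $x=x_k-U_Fw$ belongs to $\X_L$ and has norm at most $5$. However,
\[|Tx|_{>L}\geq|g_k(Tx)|>\delta/2,\]
contrary to \eqref{neg}.
\end{proof}

\section{Examples and complemented subspaces}\label{further}

\subsection{Invariantly Polish algebras}
\begin{proof}[Proof of Corollary \ref{examples}]
In each case take $B=\A$.

(a) A finite von Neumann algebra with separable predual has a faithful normal tracial state $\tau$. The norm $\nu(a)=\tau(a^*a)^{1/2}$ is invariant, and the unit ball is a closed subset of the separable space $L_2(\A,\tau)$.

(b) The uniform $2$-norm is a supremum of $2$-seminorms of tracial states, so it is invariant. Completeness of the unit ball is part of the definition of a tracially complete algebra.

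(c) A finite product is separable, and one can take $\nu=\|\cdot\|$. For a countable product take $\nu((a_n)_n)=\sum_n2^{-n}\|a_n\|$. The finitely supported sequences are $\nu$-dense, and on the unit ball $\nu$ is a complete metric for coordinatewise norm convergence.

(d) Identify $C(\beta Y)$ with the algebra of bounded continuous functions on $Y$. Choose non-empty compact sets $Y_1\subset Y_2\subset\cdots$ whose interiors cover $Y$, and put $\nu(f)=\sum_n2^{-n}\max_{Y_n}|f|$. This norm is separable because each $C(Y_n)$ is. On the unit ball it is a complete metric for locally uniform convergence.
\end{proof}

Self-adjointness of $\A$ was never used. Theorem \ref{main} therefore also applies to all weak$^*$ closed unital subalgebras of the algebras in (a), and to all separable unital operator algebras.

\subsection{A continuous dimension function}
\begin{proof}[Proof of Corollary \ref{dimension}]
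Let $M$ be a II$_1$ factor with separable predual and trace $\tau$, and let $\X$ be given by Theorem \ref{main}. Identify $\Cal(\X^n)$ with $M_n(M)$. If $P$ is a projection of $\X^n$ onto $W$, put $d(W)=(\mathrm{Tr}\otimes\tau)([P])$, where $[P]$ is the class of $P$.

Every idempotent in $M_n(M)$ is similar to a self-adjoint one, and self-adjoint ones are equivalent exactly when their traces agree. So $d(W)\in[0,n]$. Moreover, $[P]$ and $[P']$ have the same trace if and only if $[P]=ab$ and $[P']=ba$ for some $a,b\in M_n(M)$. By Atkinson's theorem, this happens if and only if there is a Fredholm operator between the ranges of $P$ and $P'$, that is, if and only if these ranges have isomorphic closed subspaces of finite codimension. Subspaces of different powers are compared inside the larger power. In particular $d(W)$ does not depend on $P$. Additivity and $d(\X)=1$ are clear.

Given $s\in[0,n]$, choose an idempotent $e\in M_n(M)$ of trace $s$, and an operator $T$ with $[T]=e$. Since $T^2-T$ is compact, the spectrum of $T$ has no accumulation points other than $0$ and $1$. So some circle with centre $1$ and radius less than $1$ misses it. The Riesz projection $P$ of $T$ for this circle satisfies $[P]=e$, and its range $W$ has $d(W)=s$.
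\end{proof}

\section{Open problems}\label{problems}

Theorem \ref{main} does not apply to a properly infinite von Neumann algebra. Such an algebra contains orthogonal projections $e_1,e_2,\ldots$, each equivalent to $1$, and their sums over the subsets of $\N$ are $1$-separated in every invariant norm.

\begin{problem}
Is $\mathcal{L}(\ell_2)$, or a type III factor, the Calkin algebra of some non-separable Banach space?
\end{problem}

The upper bound for $\|\Psi\|$ exceeds $1$ because of the correction $\tilde R_a$. By Proposition \ref{obstruction}, some correction is unavoidable for a II$_1$ factor, but it might be absorbed by a better norm.

\begin{problem}
Is the hyperfinite II$_1$ factor isometrically isomorphic to a Calkin algebra?
\end{problem}

There are only continuum many separable Banach spaces up to isomorphism. A positive answer to the last question would therefore require non-separable ones.

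\begin{problem}
Is every unital $C^*$-subalgebra of a finite von Neumann algebra with separable predual a Calkin algebra?
\end{problem}

\end{document}
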